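# The macroscopic rate of a weak slow bond in the totally asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

*Summary.* Consider the totally asymmetric simple exclusion process in which one bond has rate $r<1$ and all others have rate one. Its hydrodynamic limit is known up to a single number, the macroscopic rate $\lambda(0)$ of the slow bond. We prove that $1-\lambda(0)$ lies between $e^{-C/(1-r)}$ and $Ce^{-c/(1-r)}$. This is the order predicted by Costin, Lebowitz, Speer and Troiani. Previously $1-\lambda(0)$ was known to be positive, and to vanish faster than every power of $1-r$. Both bounds come from counting near ties along a geodesic of the homogeneous growth model.

## 1. Introduction

In the totally asymmetric simple exclusion process (TASEP), particles on $\mathbf Z$ jump one step to the right at rate one whenever the target site is empty. Janowsky and Lebowitz [JL] asked what happens on large scales when the rate of one bond is lowered to $r<1$.

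Seppäläinen [Se] proved a hydrodynamic limit for every $r$. The slow bond enters it only through a macroscopic rate $\lambda(0)=4/\kappa(r)$, where $\kappa(r)$ is the time constant of a last-passage growth model. For $r$ near one, his theorem locates this parameter only within the range $0\le\kappa(r)-4\le 1/r-1$.

Basu, Sidoravicius and Sly [BSS] proved that $\kappa(r)>4$ for all $r<1$, without an explicit bound. Sarkar, Sly and Zhang [SSZ] proved that $\kappa(r)-4=O((1-r)^p)$ for every $p$. From a series expansion, Costin, Lebowitz, Speer and Troiani [CLST] had predicted that the loss of current is exponentially small in $1/(1-r)$. This prediction is left open in [SSZ], where it is also noted that the method of [BSS] could at best give a lower bound $\exp(-C(1-r)^{-2})$.

Here we prove the predicted order from above and from below. Two ideas come from the papers just cited. From [BSS] we take the device of averaging over the position of the defect and collecting gains from nearly optimal paths on many scales. From [SSZ] we take the plan of controlling the time spent on the defect by induction on the scale. Our additions are a quadratic inequality that closes this induction without a loss at each scale, and an iteration that reuses the gains from small scales at larger ones.

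Other work has extended [Se] in different directions. Bahadoran [Ba] treated blockages in general driven systems. Basu, Sarkar and Sly [BSaS] studied the invariant measures. Butt, Georgiou and Scalas [BGS] allow rates that are discontinuous in space and time.

Section 2 states the results. Section 3 develops the estimates on geodesics. Sections 4 and 5 prove the two bounds, and Section 6 derives their consequences.

## 2. Results

### 2.1. The size of $\kappa(r)-4$

Let $Y_{i,j}$, $(i,j)\in\mathbf Z^2$, be independent exponential variables of mean one. Multiply the diagonal variables $Y_{i,i}$ by $1/r$. Let $T^r_n$ be the largest total weight of an up-right path from $(1,1)$ to $(n,n)$. As in [Se], $\kappa(r)=\lim T_n^r/n$, almost surely and in mean. The function $\kappa$ is nonincreasing and $\kappa(1)=4$.

**Theorem 2.1.** *There are constants $0<c<C<\infty$ such that for all $1/2\le r<1$,*
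$$e^{-C/(1-r)}\le\kappa(r)-4\le Ce^{-c/(1-r)}.$$

### 2.2. The hydrodynamic limit

Let $\rho_0:\mathbf R\to[0,1]$ be measurable and $v_0(x)=\int_0^x\rho_0$. Put $g_0(z)=\sup_{0\le\rho\le1}\{\rho(1-\rho)-z\rho\}$. Let $\lambda(0)=4/\kappa(r)$, and $\lambda(x)=1$ for $x\ne0$. Define
$$v^r(x,t)=\sup_w\Big\{v_0(w(0))-\int_0^t\lambda(w(s))\,g_0\Big(\frac{w'(s)}{\lambda(w(s))}\Big)ds\Big\},\tag{2.1}$$
where $w$ runs over piecewise $C^1$ curves with $w(t)=x$.

Let $\eta^n$ be exclusion processes with rate $r$ on the bond $\{0,1\}$. Assume that $n^{-1}\sum_{na<i\le nb}\eta^n_i(0)\to v_0(b)-v_0(a)$ in probability for all $a<b$. Let $J_i^n(t)$ count the jumps from site $i$ up to time $t$. Theorem 2.2 of [Se] states that, in probability,
$$\frac1nJ^n_{[na]}(nt)\to v_0(a)-v^r(a,t),\qquad \frac1n\sum_{na<i\le nb}\eta_i^n(nt)\to v^r(b,t)-v^r(a,t).\tag{2.2}$$
We can now say how far this limit is from the homogeneous limit $v^1$.

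**Theorem 2.2.** *There are constants $0<c<C<\infty$ such that for every $r\in(0,1)$ the limit in (2.2) satisfies*
$$e^{-C/(1-r)}\le\ \sup_{\rho_0,\,x,\,t>0}\frac{|v^r(x,t)-v^1(x,t)|}{t}=\frac{1-\lambda(0)}4\ \le Ce^{-c/(1-r)}.$$
*The same bounds hold for the length $\sqrt{1-\lambda(0)}$ of the interval of constant densities that the slow bond disturbs.*

Let $r_c(\rho)$ be the supremum of the rates $r$ that disturb the constant profile $\rho$. The bound of Covert and Rezakhanlou [CR] reads $1-r_c(\rho)\ge(2\rho-1)^2$. The correct order is logarithmic.

**Corollary 2.1.** *For all $\rho\neq1/2$ close enough to $1/2$,*
$$c\le\big(1-r_c(\rho)\big)\log\frac1{|2\rho-1|}\le C.$$

The proof also locates the scale at which the defect becomes visible.

**Corollary 2.2.** *There are constants $0<c<C<\infty$ with the following property. If $(1-r_n)\log n\le c$, then $2^{-4/3}n^{-1/3}(T^{r_n}_n-4n)$ converges to the GUE Tracy–Widom law. If $(1-r_n)\log n\ge C$, it tends to $+\infty$ in probability.*

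### 2.3. Remarks

*The mechanism.* Put $\varepsilon=1/r-1$. A geodesic of duration $\tau$ gains about $A\tau^{1/3}$ from the defect, where $A$ is of order $\varepsilon$ on small scales. With probability of order $A$, a competing path is close enough in weight to take over. So each doubling of $\tau$ raises $A$ by order $A^2$, and $A$ reaches order one after about $1/\varepsilon$ doublings. This is the picture of a marginally relevant defect familiar in physics [HN]. It guides the proofs but is not used in them.

*What is not proved.* The prediction in [CLST] is more specific: a loss of current proportional to $e^{-a/(1-r)}$, with $a\approx2$. We do not prove that $(1-r)\log(\kappa(r)-4)$ converges, and our constants are not explicit.

## 3. Geodesics in the growth model

Constants $c,C$ may change from line to line. They may depend on the parameters called $K$ and $\zeta$, but never on $\varepsilon$ or on a scale. Rounding to integers is suppressed where it plays no role.

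### 3.1. Notation and known results

The site $(i,j)$ lies in *row* $j$ and on *line* $i-j$. The *point* $(x,t)$ stands for the edge from site $(x+t,t)$ to site $(x+t,t+1)$.

A *path* $\pi$ from $p=(x,s)$ to $q=(x',t)$ is an up-right sequence of sites from $(x+s,s+1)$ to $(x'+t,t)$. It has *lifetime* $[s,t]$, *duration* $t-s$ and *slope* $(x'-x)/(t-s)$. It occupies the rows $(s,t]$, and it passes through one point $\bar\pi(u)=(\pi(u),u)$ at each time $u\in[s,t]$.

Let $W(\pi)$ be the sum of $Y-2$ over the sites of $\pi$. Let $\ell^y(\pi)$ be the sum of $Y$ over its sites on line $y$. Define
$$L(p,q)=\max_\pi W(\pi),\qquad L^y(p,q)=\max_\pi\{W(\pi)+\varepsilon\ell^y(\pi)\},$$
with value $-\infty$ if there is no path. The maximizers are almost surely unique. We call them the *geodesic* and the *$y$-geodesic*. The *deficit* of $\pi$ is $L(p,q)-W(\pi)$. Passing to a subpath cannot increase the deficit.

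Finally let
$$M^y(s,t]=\varepsilon\max\{\ell^y(\Gamma):\Gamma\text{ is a }y\text{-geodesic contained in the rows }(s,t]\}.$$
Every $y$-geodesic in these rows has deficit at most $M^y(s,t]$.

We use five known facts about the homogeneous model.

**(K1)** The passage time $T$ across a $k\times l$ rectangle satisfies $Ee^{(w-z)T}\le(w/z)^k((1-z)/(1-w))^l$ for $0<z<w<1$. This is a consequence of an identity of Rains [EJS, Lemma 3.1]. Take $z=1/2$ or $w=1/2$ according as $k\ge l$ or $k<l$, and expand the logarithms. The result is
$$Ee^{\theta L((0,0),(x,s))}\le C\exp(Cs\theta^3-\theta^2|x|),\qquad0<\theta\le1/4.\tag{3.1}$$

**(K2)** Let $q-p=(x,s)$ with $|x|\le s/2$, and let $a\ge1$. Outside an event of probability $Ce^{-ca}$,
$$|L(p,q)+(\sqrt{s+x}-\sqrt s)^2|\le as^{1/3},$$
and every path from $p$ to $q$ with deficit at most $as^{1/3}$ stays within $as^{2/3}$ of the chord $pq$. See [LR, Thm. 2] and [BGZ, Prop. C.8].

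**(K3)** The first estimate of (K2) holds, with the same probability bound, simultaneously for all $p$ in the first third and $q$ in the last third of a parallelogram of duration $s$, width $s^{2/3}$ and slope in $[-1/2,1/2]$. See [BGZ, Thm. 4.2]. Both (K2) and (K3) are recalled in [SSZ, Sect. 2].

**(K4)** Let $G_1\le\dots\le G_m$ be the passage times from a corner of a rectangle to the sites of the opposite row. There are functions $a_k$ of the weights in the rectangle such that, given $G_m$ and $(a_k)$, the vector $(G_k)_{k<m}$ is uniform on
$$\{G_1\le\dots\le G_m,\ G_k\ge a_k\text{ for }k<m\}.$$
Indeed, the $G_k$ form the outer edge of an RSK Gelfand–Tsetlin pattern, which is uniform given its shape [OSZ, Sect. 8].

**(K5)** Along any sequence $n\to\infty$ there is a coupling in which, almost surely,
$$n^{-1/3}L\big((xn^{2/3},sn),(x'n^{2/3},tn)\big)\to\mathcal L(x,s;x',t)$$
locally uniformly on $\{s<t\}$ [DV]. The continuous function $\mathcal L$ is the directed landscape [DOV], with scaling constants absorbed. The variable $\mathcal L(0,0;x,1)+x^2/4$ is $2^{4/3}$ times a GUE Tracy–Widom variable, and has negative mean. The following hold almost surely.

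1. As $t-s\to0$, $\mathcal L(x,s;x',t)+(x'-x)^2/(4(t-s))\to0$ uniformly on bounded sets. Geodesics between rational points are unique [DOV].
2. The geodesics whose pairs of endpoints lie in a compact subset of $\{s<t\}$ form a compact set, in the Hausdorff metric on graphs [DSV, Sect. 3].
3. Suppose $g$ is the only geodesic between its endpoints. Then geodesics whose endpoints converge to those of $g$ eventually coincide with $g$ on any given compact subinterval of its open lifetime [DSV, Lemma 3.3].
4. Every geodesic is a limit, in the sense of item 3, of geodesics with rational endpoints [Bh1, Da].

Call $(x,t)$ *$(\tau,a)$-tame* if
$$|L(p,q)+\xi^2/(4s)|\le a\tau^{1/3}$$
for all $p,q$ in the box $[x-a^5\tau^{2/3},x+a^5\tau^{2/3}]\times[t-6\tau,t+6\tau]$ with $q-p=(\xi,s)$ and $s\ge\tau/3$.

These pairs are covered by $Ca^C$ parallelograms as in (K3). Replacing $(\sqrt{s+\xi}-\sqrt s)^2$ by $\xi^2/(4s)$ costs at most $Ca^{15}$. Hence for $1\le a\le\tau^{1/100}$,
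$$P\{\text{some }(x,0)\text{ with }|x|\le\tau^{2/3}\text{ is not }(\tau,a)\text{-tame}\}\le Ce^{-ca}.\tag{3.2}$$

Strict convexity of the parabola gives the following *chord property* of a tame box. Suppose three of its points $p_1,p_2,p_3$, with successive time gaps at least $\tau/3$, lie on a path of deficit at most $\tau^{1/3}$. Then $p_2$ is within $C\sqrt a\,\tau^{2/3}$ of the chord $p_1p_3$.

### 3.2. Paths close to a geodesic

For intervals $I,I'$ let $L_s(I,I')$ be the maximum of $L$ from $I\times\{0\}$ to $I'\times\{s\}$.

**Lemma 3.1.** *(a) Let $s\le16\tau$. If $I,I'$ have length at most $\tau^{2/3}$ and are at distance $d\tau^{2/3}$, then $E\exp\{L_s(I,I')/(4\tau^{1/3})\}\le Ce^{-d/16}$.*

*(b) There are $\beta,\theta_0\in(0,1)$ and $s_0$ such that, if $s\ge s_0$ and $I,I'$ have length at most $\beta s^{2/3}$, then $E\exp\{\theta s^{-1/3}L_s(I,I')\}\le e^{-c\theta}$ for $0<\theta\le\theta_0$.*

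*Proof.* (a) Join the maximizing pair by geodesics to fixed points of $I\times\{-2\tau\}$ and $I'\times\{s+2\tau\}$. Given the rows $(0,s]$, the two added weights have mean at least $-C\tau^{1/3}$, by (K2). Apply the conditional Jensen inequality, and then (3.1) with $\theta=\tau^{-1/3}/4$.

(b) Let $Z=s^{-1/3}L_s(I,I')$ and use (a) with $\tau=s$. If $d$ exceeds a large constant, the claim follows from (a) and Jensen's inequality.

For bounded $d$ use (K5), the continuity of $\mathcal L$, and the uniform integrability of $Z^+$ supplied by (a). These give $E[Z\vee(-B)]\le-c$ once $B$ is large, $\beta$ is small and $s$ is large. Now expand $E e^{\theta(Z\vee(-B))}$ to second order in $\theta$, bounding the remainder by (a). ∎

The next lemma uses Harris' inequality in the manner of [BSS], [GH] and [MSZ, Sect. 7.2].

**Lemma 3.2.** *Let $\varepsilon\ge0$, and let $\Gamma$ be the $y$-geodesic between two fixed points. Fix times $t_0<\dots<t_m$ in its lifetime, with $u_i=t_i-t_{i-1}\in[s_0,\tau]$. Fix numbers $b_i$ with $2\max(b_{i-1},b_i)\le\beta u_i^{2/3}$, and let $a\ge0$. Consider the event that some path $\pi$ with lifetime $[t_0,t_m]$ shares no site with $\Gamma$, satisfies $|\pi(t_i)-\Gamma(t_i)|\le b_i$ for all $i$, and has $W(\pi)\ge-a\tau^{1/3}$. Its probability is at most*
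$$\exp\Big(a-c\sum_{i=1}^m(u_i/\tau)^{1/3}\Big).$$

*Proof.* For a fixed path $\sigma$, let $A_\sigma$ be this event with $\sigma$ in place of $\Gamma$. It depends only on the weights off $\sigma$, and is increasing in them. The event $\{\Gamma=\sigma\}$ is decreasing in the same weights. So $P(\Gamma=\sigma,A_\sigma)\le P(\Gamma=\sigma)P(A_\sigma)$.

On $A_\sigma$, a sum of $m$ independent variables of the form $L_{u_i}(I,I')$ is at least $-a\tau^{1/3}$. Apply the exponential Chebyshev inequality with parameter $\theta_0\tau^{-1/3}$ and Lemma 3.1(b), and sum over $\sigma$. ∎

Write $B_n(K)=[-Kn^{2/3},Kn^{2/3}]\times[0,n]$.

**Lemma 3.3.** *Fix $K,\zeta>0$ and let $\delta_n\to0$. Let $\mathcal P_n$ consist of the paths with endpoints in $B_n(K)$, duration at least $\zeta n$, and deficit at most $\delta_nn^{1/3}$. Let $\mathcal P$ be the compact set of landscape geodesics with endpoints in $[-K,K]\times[0,1]$ and duration at least $\zeta$. In the coupling (K5), the largest distance from the rescaled graph of a member of $\mathcal P_n$ to $\mathcal P$ tends to zero in probability.*

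*Proof.* Extend each member of $\mathcal P_n$ by geodesics to $(0,-n)$ and $(0,2n)$. By (K5), the largest deficit of the extended paths, divided by $n^{1/3}$, is tight. By (K2), the members of $\mathcal P_n$ therefore all stay in $B_n(K')$, with probability close to one if $K'$ is large. It suffices to show that, almost surely, every sequence $\pi_n\in\mathcal P_n$ so confined has a subsequence converging to a geodesic.

Suppose that the rescaled points $p_n,q_n$ converge to $(x,s)$ and $(x',s)$. By superadditivity, for each $u>0$,
$$\limsup n^{-1/3}L(p_n,q_n)\le\mathcal L(x,s-u;x',s+u)-\mathcal L(x,s-u;x,s)-\mathcal L(x',s;x',s+u).$$
As $u\to0$, the right side tends to $0$ if $x=x'$ and to $-\infty$ otherwise.

Thus $n^{-1/3}L$ is bounded above over all pairs in $B_n(K')$. Moreover a path that moves a distance of order $n^{2/3}$ in time $o(n)$ has rescaled weight tending to $-\infty$. Since $n^{-1/3}W(\pi_n)$ is bounded below, the rescaled $\pi_n$ are asymptotically equicontinuous. Along any limit curve $\mathcal L$ is additive, so that curve is a geodesic. ∎

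We can now reduce all geodesics in a box to finitely many with fixed endpoints.

**Lemma 3.4.** *Given $K\geq1$ and $0<\zeta\le1/10$, there are $K'$ and $\delta>0$ with the following property. For each large $n$ there is a deterministic list of at most $K'$ pairs $(p_i,q_i)$ in $B_n(K')$, with durations at least $\zeta n$. For any $\varepsilon\ge0$ and $y$, let $\Gamma_i^y$ be the $y$-geodesic from $p_i$ to $q_i$. Outside an event of probability $\zeta$, the inequality $M^y(0,n]\le\delta n^{1/3}$ implies this statement:*

*Every $y$-geodesic with endpoints in $B_n(K)$ and lifetime $[s,t]$, $t-s\ge3\zeta n$, coincides on $[s+\zeta n,t-\zeta n]$ with some $\Gamma^y_i$ whose lifetime contains $[s+\zeta n/2,t-\zeta n/2]$.*

*Proof.* Take a landscape geodesic $g$ with endpoints in $[-K,K]\times[0,1]$ and lifetime $[s,t]$, $t-s\ge3\zeta$. Apply item 4 of (K5) to a slightly shortened $g$. This gives a rational geodesic with lifetime inside $[s,t]$ that agrees with $g$ on $[s+\zeta/8,t-\zeta/8]$. That part of $g$ is then the only geodesic between its ends. By item 3, all geodesics near $g$ agree with it on $[s+\zeta/5,t-\zeta/5]$.

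By compactness, finitely many rational geodesics contain the parts $g|_{[s+\zeta/4,t-\zeta/4]}$ of all such $g$. Fix a deterministic finite list of rational pairs that suffices with probability $1-\zeta/2$. Scale it to get the $(p_i,q_i)$.

Suppose no $\delta$ works for this list. Then the failure probability exceeds $\zeta$ along some sequences $n\to\infty$, $\delta_n\to0$, $\varepsilon_n$, $y_n$. On $\{M^y(0,n]\le\delta_nn^{1/3}\}$, Lemma 3.3 applies to all the $y$-geodesics in question. So, apart from probability $\zeta/2+o(1)$, each $y$-geodesic $\Gamma$ of the statement stays within $o(n^{2/3})$ of some $\Gamma_i^y$ during $[s+\zeta n/3,t-\zeta n/3]$, uniformly in $\Gamma$.

Divide $[0,n]$ into intervals of length $\zeta n/10$. By (K5) there is a constant $a$ such that, apart from probability $\zeta/10$, each $\Gamma$ has weight at least $-an^{1/3}$ on each of these intervals that it crosses. Cut each interval into $m$ equal parts and apply Lemma 3.2 to each $\Gamma_i^y$, with $\tau=n$. The resulting bound is $\exp(a-cm^{2/3})$. Choose $m$ so that its sum over $i$ and over the intervals is below $\zeta/10$.

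Off these events, $\Gamma$ shares a site with its $\Gamma_i^y$ before time $s+\zeta n$ and again after time $t-\zeta n$. By uniqueness they coincide in between. The failure probability is thus at most $7\zeta/10+o(1)$, a contradiction. ∎

### 3.3. The environment along a geodesic

For the rest of Section 3, fix $K\ge1$ and $0<\zeta\le1/10$, and let $n$ be large. Let $\gamma$ be the geodesic from $(0,0)$ to $(x_n,n)$, where $|x_n|\le Kn^{2/3}$. The symbols $\bar P$, $\bar E$ and $\|\cdot\|_p$ include an average over an independent uniform integer time $t\in[\zeta n,(1-\zeta)n]$.

The first estimate is of greedy lattice animal type.

**Lemma 3.5.** *Let $1\le\tau\le n$. Suppose $F(x,t)\ge0$ depends only on the rows $(t-8\tau,t+8\tau]$. Suppose also that $E\max_{x\in I}F(x,t)^4\le A^4$ for every $t$ and every interval $I$ of length $\tau^{2/3}$. Then $\bar EF(\bar\gamma(t))\le CA$.*

*Proof.* Let $t_1<\dots<t_J$ be the times of $(0,n)$ in one residue class modulo $16\tau$, and put $t_0=0$, $t_{J+1}=n$. Let $k_j=\lfloor\gamma(t_j)\tau^{-2/3}\rfloor$ and $V=\sum_j|k_j-k_{j-1}|$. Sum the bound of Lemma 3.1(a) over all possible sequences $(k_j)$, using the independence of disjoint sets of rows. This gives
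$$E\exp\Big(\frac{W(\gamma)}{4\tau^{1/3}}+\frac V{32}\Big)\le C^{J+1}.\tag{3.3}$$
Since $EW(\gamma)\ge-Cn^{1/3}$, Jensen's inequality yields $EV\le Cn/\tau$.

For $a=1,2,4,\dots$, let $N_a$ count the $j\in[1,J]$ with $F(\bar\gamma(t_j))>aA$. Sum over the set of these indices and over their values $k_j$. By the triangle inequality, $V$ is at least the variation along that subsequence. Therefore
$$Ee^{N_a-V/a^2}\le\Big(1+ea^{-4}\sum_{k\in\mathbf Z}e^{-|k|/a^2}\Big)^J\le e^{CJ/a^2}.$$
Hence $EN_a\le Cn/(\tau a^2)$. Since $\sum_jF(\bar\gamma(t_j))\le A(J+\sum_aaN_a)$, this sum has mean at most $CAn/\tau$. Add up the residue classes. ∎

Call $t$ *$(\tau,a)$-regular* if $\bar\gamma(t)$ is $(\tau,a)$-tame and $\gamma$ oscillates by at most $a\tau^{2/3}$ on $[t-3\tau,t+3\tau]\cap[0,n]$.

**Lemma 3.6.** *For $\tau\le n$ and $1\le a\le\tau^{1/100}$, $\bar P\{t\text{ is not }(\tau,a)\text{-regular}\}\le Ce^{-ca}$.*

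*Proof.* We may take $a$ large. Put $\tau_k=2^k\tau$ and $a_k=2^{k/100}a$. Let $o_k$ be the oscillation of $\gamma$ on $[t-3\tau_k,t+3\tau_k]\cap[0,n]$. Let $k_*$ be the least $k\geq0$ with $6\tau_k>\zeta n$.

By (K2), (3.2) and Lemma 3.5, two things hold outside an event of $\bar P$-probability $Ce^{-ca}$. First, $o_{k_*}\le a_{k_*}\tau_{k_*}^{2/3}$. Second, $\bar\gamma(t)$ is $(\tau_k,a_k)$-tame for all $k\le k_*$.

Suppose $k<k_*$ and $o_{k+1}\le a_{k+1}\tau_{k+1}^{2/3}$. Apply the chord property with outer points $\bar\gamma(t\pm6\tau_k)$. It gives
$$o_k\le\tfrac12o_{k+1}+C\sqrt{a_k}\,\tau_k^{2/3}\le(0.8a_k+C\sqrt{a_k})\tau_k^{2/3}\le a_k\tau_k^{2/3}.$$
Downward induction to $k=0$ completes the proof. ∎

At time $t$ define
$$h^-(x)=L((0,0),(x,t)),\qquad h^+(x)=L((x,t),(x_n,n)),\qquad S=h^-+h^+.$$
The function $S$ is finite on $[-t,x_n+n-t]$ and is maximal at $X=\gamma(t)$. For an integer $b\ge1$ put
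$$\Lambda_b(t)=\sqrt b\wedge\Big(1+b^{-1/2}\max_{|x-X|\le3b}\sum_\pm|h^\pm(x)-h^\pm(X)|\Big).$$
Then for every $p<\infty$,
$$\|\Lambda_b(t)\|_p\le C_p\qquad\text{for }b\le(\zeta n/2)^{2/3}.\tag{3.4}$$

To see this, let $\tau=\lceil b^{3/2}\rceil$ and suppose $t$ is $(\tau,a)$-regular with $a\ge2$. Routing through $\bar\gamma(t\pm\tau)$ gives $h^\pm(x)-h^\pm(X)\ge-Ca\sqrt b$ for $|x-X|\le3b$. The sum of these two differences is nonpositive, so $\Lambda_b\le Ca$. Now (3.4) follows from Lemma 3.6 and the bound $\Lambda_b\le\sqrt b$.

### 3.4. Near ties

Let $\mathcal G_t$ be generated by $\gamma(t)$ and the rows up to $t$. It determines $\gamma$ on $[0,t]$, so it increases with $t$. Define
$$\Delta_b(t)=S(X)-\max_{|x-X|\ge b}S(x).$$
Let $E_b(\delta)$ be the event that $S(x)\ge S(X)-\delta\sqrt b$ for some $x\in(X+b,X+3b)$.

We estimate these by Gibbs resampling in the spirit of [CH]. For estimates on near ties in Brownian last-passage percolation, see [GH] and [Bh2]. Here we need a bound that is linear in $\delta$ and conditional on $\mathcal G_t$.

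**Lemma 3.7.** *(a) For all $\delta>0$,*
$$P\{\Delta_b(t)\le\delta\sqrt b,\ \Lambda_b(t)\le\sqrt b/4\mid\mathcal G_t\}\le C\delta\,E[\Lambda_b(t)\mid\mathcal G_t].$$

*(b) For each $a\ge1$ there are $c_a>0$ and $b_a$ with the following property. Let $0<\delta\le1$, and let $b$ range over $J$ distinct powers of $4$, all at least $b_a$. The probability that $\Lambda_b(t)\le a$ for at least half of them, while no $E_b(\delta)$ occurs, is at most $(1-c_a\delta)^{J/2}$.*

*Proof.* Up to an additive constant, $G(x)=h^+(x)-2x$ is a profile of the kind in (K4). It is independent of the rows up to $t$. Condition on those rows, on the data in (K4), and on $X$.

Take an interval $[z-b,z+b]$ on which $S$ is finite, and set
$$U=G(z-b)-G(z),\qquad V=G(z)-G(z+b).$$
Condition further on $G$ outside $(z-b,z+b)$, and on the ratios of the increments of $G$ within each half of the interval. Then $2m=U+V$ is known, and only $V$ remains random.

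By (K4), $V$ has density proportional to
$$f(v)=\big(v(2m-v)\big)^{b-1},$$
restricted to the values allowed by the lower bounds $a_k$ and by the value of $X$. For $|x-z|<b$, $S(x)$ is an affine function of $V$ with slope in $(0,1]$. The slope is $1$ at $x=z$.

(a) Take $z=X$. Raising $V$ preserves all the constraints, so the allowed values form an interval $[v_1,2m]$. On it, $\Delta_b$ is nonnegative and has slope one. So $\Delta_b\le\delta\sqrt b$ forces $V\le v_1+\delta\sqrt b$.

The conditional density is largest at $v_*=v_1\vee m$. We may assume that $\Lambda_b\le\sqrt b/4$ has positive conditional probability. Then $b\ge16$, and both $v_*$ and $2m-v_*$ lie in $[7b/4,9b/4]$. Put $\Lambda_*=1+(v_*-m)/\sqrt b$, so that $\Lambda_*\le\sqrt b$.

On $[v_*,v_*+\sqrt b/\Lambda_*]$ we have $|(\log f)'|\le2\Lambda_*/\sqrt b$. So the conditional density is everywhere at most $e^2\Lambda_*/\sqrt b$, and our event has conditional probability at most $e^2\delta\Lambda_*$. Also $V\ge v_*$ with conditional probability at least $1/2$, and in that case $\Lambda_b\ge\Lambda_*$. Thus $\Lambda_*$ is at most twice the conditional mean of $\Lambda_b$. This proves (a).

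(b) Take $z=X+2b$, simultaneously for all those $b$ for which $S$ is finite on $[X+b,X+3b]$. These intervals are disjoint, so the corresponding variables $V$ are conditionally independent.

Let $v_b$ be the value of $V$ at which $\max_{|x-z|<b}S(x)$ reaches $S(X)$. Call $b$ *favorable* if $3b\le2m\le5b$ and $|v_b-m|\le3a\sqrt b$. This property is determined by the conditioning.

If $\Lambda_b\le a$ and $b_a$ is large, then $b$ is favorable. Indeed, $U$ and $V$ are then within $2a\sqrt b$ of $2b$, and $0\le v_b-V\le S(X)-S(z)\le a\sqrt b$.

For favorable $b$, the allowed values of $V$ form an interval with right endpoint $v_b$. The event $E_b(\delta)$ occurs if $V\ge v_b-\delta\sqrt b$. From $f(m+u)=(m^2-u^2)^{b-1}$ we get $f\ge c_ab^{-1/2}\int_0^{2m}f$ on $[v_b-\sqrt b,v_b]$. So $E_b(\delta)$ has conditional probability at least $c_a\delta$. Conditional independence gives (b). ∎

Let $D_\tau(t)$ be the least deficit of a path that has the endpoints of $\gamma$ and shares no site with $\gamma$ in the rows $(t,t+\tau]$. Put $D_\tau(t)=\infty$ if there is no such path.

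**Proposition 3.1.** *For $1\le\tau\le n$ there are events $\mathcal N_t$ and $\mathcal G_t$-measurable variables $R_t$, with $\bar P(\mathcal N_t)\le C\tau^{-2}$ and $\|R_t\|_2\le C$, such that*
$$P\{D_\tau(t)\le\delta\tau^{1/3},\ \mathcal N_t^c\mid\mathcal G_t\}\le\delta R_t\qquad\text{for all }\delta>0.$$
*For $\tau=1$ we take $\mathcal N_t$ to be the whole space.*

*Proof.* For bounded $\tau$ the whole space will do. Since $D_\tau$ increases with $\tau$, we may assume $\tau\le\zeta n/4$. We shall have $R_t\ge1$, so we may also assume $\delta\le1$.

Put $m_*=\lfloor\tau^{1/4}\rfloor$, $t_0=t$, and
$$u_i=\lfloor\tau/(2i^2)\rfloor,\qquad t_i=t_{i-1}+u_i,\qquad b_i=\lfloor\beta u_{i+1}^{2/3}/2\rfloor.$$
For $i\le m_*$ we have $t_i\le t+\tau$ and $b_i\ge c\tau^{2/3}(i+1)^{-4/3}\ge c\tau^{1/3}$.

Let $\mathcal T_m$ be the event that some path $\pi$ with lifetime $[t_0,t_m]$ and deficit at most $\tau^{1/3}$ shares no site with $\gamma$ and satisfies $|\pi(t_i)-\gamma(t_i)|<b_i$ for all $i\le m$. This event belongs to $\mathcal G_{t_m}$. Let $\mathcal T_{-1}$ and $\mathcal T_0$ be the whole space.

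If $t$ is $(\tau,m^{1/25})$-regular and $m$ is large, such a path has weight at least $-Cm^{2/25}\tau^{1/3}$. Also $\sum_{i\le m}(u_i/\tau)^{1/3}\ge cm^{1/3}$. Lemmas 3.2 and 3.6 therefore give, for every $p$,
$$\bar P(\mathcal T_m)\le C_pm^{-p},\qquad1\le m\le m_*.\tag{3.5}$$

Suppose $D_\tau(t)\le\delta\tau^{1/3}$ and $\mathcal T_{m_*}$ fails. There is a first $m\le m_*$ for which the minimizing path is at distance at least $b_m$ from $\gamma$ at time $t_m$. Then $\mathcal T_{m-1}$ holds, and
$$\Delta_{b_m}(t_m)\le\delta\tau^{1/3}\le C\delta(m+1)^{2/3}\sqrt{b_m}.$$
Apply Lemma 3.7(a) at time $t_m$. The required inequality follows with
$$\mathcal N_t=\mathcal T_{m_*}\cup\bigcup_{m=0}^{m_*}\{\Lambda_{b_m}(t_m)>\sqrt{b_m}/4\},$$
$$R_t=1+C\sum_{m=0}^{m_*}(m+1)^{2/3}E[\mathbf 1_{\mathcal T_{m-1}}\Lambda_{b_m}(t_m)\mid\mathcal G_t].$$
The bounds on $\mathcal N_t$ and $R_t$ follow from (3.5), from (3.4) with $\zeta/2$ in place of $\zeta$, and from the inequalities of Markov and Hölder. ∎

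Rotating the lattice by a half turn exchanges past and future. So every statement above has a mirror image, which we also use.

## 4. Proof of Theorem 2.1: the upper bound

### 4.1. Moments of $M$

The variable $M^y(s,t]$ depends only on the rows $(s,t]$, and its law depends only on $t-s$. It is monotone and subadditive in the interval. On a single row it is $\varepsilon$ times an exponential variable. Define
$$\mu(\tau)=\max_{1\le s\le\tau}s^{-1/3}EM^0(0,s].$$
Then $\varepsilon\le\mu(\tau)\le\varepsilon\tau^{2/3}$ and $\mu(\tau+1)\le2\mu(\tau)$.

**Lemma 4.1.** *If $P\{M^0(0,\tau]>m\}\le1/2$, then $\|M^0(0,\tau]\|_p\le C_p(m+\varepsilon\tau^{1/3})$. In particular, $\|M^0(0,\tau]\|_p\le C_p\,\mu(\tau)\tau^{1/3}$. The constants depend only on $p$.*

*Proof.* Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first $t$ with $M^0(\sigma_k,t]>m$. These are stopping times with independent, identically distributed increments. So the number $N$ of $k\ge1$ with $\sigma_k\le\tau$ satisfies $P(N\ge k)\le2^{-k}$. By subadditivity,
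$$M^0(0,\tau]\le(N+1)m+N\varepsilon\max_{1\le j\le\tau}Y_{j,j}.$$
This gives the first claim. For the second, take $m=2EM^0(0,\tau]$. ∎

### 4.2. Fixed endpoints

**Proposition 4.1.** *In the setting of Section 3.3, let $\Gamma^y$ be the $y$-geodesic with the endpoints of $\gamma$. If $\mu(n)\le1$, then*
$$\sum_{|y|\le Kn^{2/3}}\varepsilon\,E\,\ell^y\big(\Gamma^y|_{[\zeta n,(1-\zeta)n]}\big)\le Cn\big(\varepsilon+\mu(n)^2\log n\big).$$

*Proof.* The sum $\sum_y\ell^y(\gamma)$ is the total of the weights $Y$ on $\gamma$. So the sites that $\Gamma^y$ shares with $\gamma$ contribute at most $C\varepsilon n$. The remaining sites form *excursions*, which are maximal runs of sites of $\Gamma^y$ off $\gamma$.

*Step 1: assigning scales and times.* Suppose an excursion leaves $\gamma$ from a site in row $s$ and returns at a site in row $s'>s$. If $s'-s<8$, assign to it the scale $\tau=1$ and the time $t=s$. Otherwise assign the power of two $\tau$ with $4\tau\le s'-s<8\tau$, and the $\tau$ times $t\in[s+\tau,s+2\tau)$.

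For a given $y$, no time is assigned to two excursions. In all cases $[s,s']\subset(t-8\tau,t+8\tau]$. If $\tau\ge2$, then also $(t-\tau,t+\tau]\subset(s,s')$.

We need only the excursions that meet the rows $(\zeta n,(1-\zeta)n]$. Their times $t$ are at least $\zeta n/10$ from $0$ and from $n$. So from now on we use Sections 3.3 and 3.4 with $\zeta/10$ in place of $\zeta$.

*Step 2: an excursion is a near tie.* Divide the value $\varepsilon\ell^y$ of an excursion equally among its times $t$. We treat the terms in which this value is positive and at least half of it comes from rows up to $t$. The other terms are handled by the mirror argument. Put
$$Z_y=2\tau^{-1/3}M^y(t-8\tau,t].$$
The value of the excursion is then at most $Z_y\tau^{1/3}$.

Substitute the excursion into $\gamma$. Since $\Gamma^y$ prefers the excursion, the deficit of the new path is at most the value of the excursion. Hence $D_\tau(t)\le Z_y\tau^{1/3}$ if $\tau\ge2$.

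Moreover the following event $A_y$ occurs: some path from $(0,0)$ to time $t$ has deficit at most $Z_y\tau^{1/3}$, agrees with $\gamma$ up to time $(t-8\tau)^+$, and visits line $y$ afterwards.

Both $Z_y$ and $A_y$ are $\mathcal G_t$-measurable. So Proposition 3.1 can be applied with $\delta=Z_y$. It bounds the mean contribution of scale $\tau$ by
$$Cn\,\bar E\big[R_t\Sigma_2+\mathbf 1_{\mathcal N_t}\Sigma_1\big],\qquad\text{where }\ \Sigma_k=\tau^{-2/3}\sum_{|y|\le Kn^{2/3}}\mathbf 1_{A_y}Z_y^k.\tag{4.1}$$

*Step 3: the sum over lines.* We claim that
$$\|\Sigma_k\|_2\le C\mu(\tau)^k,\qquad k=1,2.\tag{4.2}$$
For $j\ge0$ let
$$I_j=\{y:j\le|y-\gamma(t)|\tau^{-2/3}<j+1\},\qquad V_{j,k}=\tau^{-2/3}\sum_{y\in I_j}Z_y^k.$$
As $\gamma(t)$ ranges over an interval of length $\tau^{2/3}$, the sets $I_j$ together contain at most $C\tau^{2/3}$ lines. So Lemma 4.1, and Lemma 3.5 applied to $V_{j,k}^4$, give $\|V_{j,k}\|_4\le C_k\mu(\tau)^k$ for all $j$ and $k$.

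For $j\ge1$, let $H_j$ be the event that $A_y$ holds for some $y\in I_j$ with $|y|\le Kn^{2/3}$ and $Z_y\le j^{1/3}$. Then
$$\Sigma_k\le V_{0,k}+\sum_{j\ge1}\big(\mathbf 1_{H_j}V_{j,k}+j^{-2}V_{j,k+6}\big).$$
Since $\mu(\tau)\le1$, (4.2) will follow once we show that $\bar P(H_j)\le C\exp(-cj^{1/100})$.

Take $j$ large, and set $\sigma=8j\tau$ and $a=j^{1/100}$. The lines of $I_j$ are at distance at least $j^{1/3}\sigma^{2/3}/4$ from $\gamma(t)$. If $3\sigma>\zeta n/10$, then $H_j$ forces $|\gamma(t)|\ge(cj^{1/3}-K)n^{2/3}$, and (K2) gives the bound.

Otherwise, suppose that $H_j$ holds and $t$ is $(\sigma,a)$-regular. The path in $A_y$ has deficit at most $\sigma^{1/3}$. It passes through $p_1=\bar\gamma(t-3\sigma)$, $p_2=\bar\gamma(t-2\sigma)$ and $\bar\gamma(t-\sigma)$. Stop it at the first later site whose line is at distance at least $a^2\sigma^{2/3}$ from $\gamma(t)$, and let $p_3$ be the resulting endpoint.

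All three points lie in the tame box. But $p_2$ is at distance at least $(a^2/3-2a)\sigma^{2/3}$ from the chord $p_1p_3$, which contradicts the chord property. So $H_j$ implies that $t$ is not regular, and Lemma 3.6 gives the bound. This proves (4.2).

By (4.2) and the Cauchy–Schwarz inequality, the quantity (4.1) is at most
$$Cn\big(\mu(\tau)^2+\tau^{-1}\mu(\tau)\big)\le Cn\big(\mu(n)^2+\varepsilon\tau^{-1/3}\big).$$
Sum over the powers of two $\tau\le n$. ∎

### 4.3. The quadratic inequality

**Proposition 4.2.** *There are absolute constants $\mu_*>0$ and $C_0\ge1$ such that $\mu(n)\le\mu_*$ implies*
$$\mu(n)\le C_0\big(\varepsilon+\mu(n)^2\log n\big).$$

*Proof.* In this proof $C$ is absolute, and dependence on $\zeta$ is shown explicitly. Apply Lemma 3.4 with $K=2$ and a small $\zeta$, to be fixed below. Put $\mu_*=\min(1,\delta/10)$. Let $n$ be large and $0\le y\le n^{2/3}$.

Let $M_*^y$ be the maximum of $M^y$ over the subintervals of $(0,n]$ of length at most $3\zeta n$. Each such subinterval lies in one of $C/\zeta$ fixed intervals of length $6\zeta n$. Lemma 4.1 with $p=6$ gives
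$$EM_*^y\le C\zeta^{-1/6}\zeta^{1/3}\mu(n)n^{1/3}.$$

Remove a time interval $\zeta n/2$ from both ends of each $\Gamma_i^y$, and let $U^y$ be the sum of $\varepsilon\ell^y$ over these shortened paths. Proposition 4.1, averaged over $y$, provides a line $y\in[0,n^{2/3}]$ with
$$EU^y\le C_\zeta\big(\varepsilon+\mu(n)^2\log n\big)n^{1/3}.$$

The maximum $M^y(0,n]$ is attained by a $y$-geodesic that starts and ends on line $y$. Its endpoints lie in $B_n(2)$. By Lemma 3.4,
$$M^y(0,n]\le U^y+2M_*^y$$
outside an event of probability $\zeta+\mu(n)/\delta\le1/4$. So the hypothesis of Lemma 4.1 holds with $m=4E(U^y+2M^y_*)$. We obtain
$$n^{-1/3}EM^0(0,n]\le C_\zeta\big(\varepsilon+\mu(n)^2\log n\big)+C\zeta^{1/6}\mu(n).$$

Fix $\zeta$ so that $C\zeta^{1/6}\le1/2$. For bounded $n$ the inequality also holds, because $\mu(n)\le\varepsilon n^{2/3}$. Apply it to every $n'\le n$, take the maximum, and absorb $\mu(n)/2$ on the left. ∎

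Now let $4C_0\varepsilon\le\mu_*$. We claim that
$$\mu(n)\le2C_0\varepsilon\qquad\text{whenever }\log n\le1/(16C_0^2\varepsilon).\tag{4.3}$$
This holds for $n=1$. If it holds for $n-1$, then $\mu(n)\le4C_0\varepsilon$. Proposition 4.2 improves this to $\mu(n)\le C_0\varepsilon+16C_0^3\varepsilon^2\log n\le2C_0\varepsilon$.

Finally,
$$0\le T_n^r-T_n^1\le M^0(0,n].\tag{4.4}$$
Apply (4.4) to the multiples of $n$ and use subadditivity. This gives $\kappa(r)-4\le EM^0(0,n]/n\le\mu(n)n^{-2/3}$ for every $n$. The largest $n$ allowed in (4.3) yields $\kappa(r)-4\le Ce^{-c/\varepsilon}$ for small $\varepsilon$. Monotonicity of $\kappa$ extends this to $r\ge1/2$. ∎

## 5. Proof of Theorem 2.1: the lower bound

### 5.1. Cheap detours

An *$(\alpha,\delta)$-detour* of a geodesic $\sigma$ is a path $\pi$ whose lifetime $I$, of length $N$, lies in that of $\sigma$, and which has these four properties.

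1. $\pi\ge\sigma$ on $I$, with equality at both ends, and $\pi$ is a geodesic on each half of $I$.
2. The deficit of $\pi$ is at most $\delta N^{1/3}$.
3. On $I$, the values of $\pi$ and $\sigma$ lie in a common interval of length $N^{2/3}/\alpha$.
4. $\sum_{s\in I}(\pi(s)-\sigma(s))\ge\alpha N^{5/3}$.

One scale supplies such a detour with probability of order $\delta$. We first show that $C/\delta$ scales are enough to make one likely.

**Lemma 5.1.** *In the setting of Section 3.3 there are $\alpha\in(0,1)$ and $C$ with the following property. Let $0<\delta\le1$, $N_0\ge C$ and $n\ge N_0e^{C/\delta}$. With $\bar P$-probability at least $1-\zeta$, the time $t$ is the midpoint of an $(\alpha,\delta)$-detour of $\gamma$ with duration in $[N_0,\zeta n]$.*

*Proof.* Consider $b=4^i$ and $\tau=b^{3/2}$ for $J=\lceil B/\delta\rceil$ consecutive values of $i$, starting from the first with $\tau\ge N_0$. We choose constants $a,B,H,K_1,\alpha_1$ in this order. The constant $C$ of the statement comes last. It is so large that all our $\tau$ are large and satisfy $2H\tau\le\zeta n$.

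By (3.4) and Markov's inequality, we can choose $a$ so that $\Lambda_b\le a$ for half of the scales, with $\bar P$-probability at least $1-\zeta/4$. By Lemma 3.7(b), we can then choose $B\ge1$ so that some $E_b(\delta)$ occurs with $\bar P$-probability at least $1-\zeta/2$.

On $E_b(\delta)$, take $x$ as in its definition. Let $\pi$ be the best path with the endpoints of $\gamma$ that passes through $(x,t)$. Its deficit is at most $\delta\tau^{1/3}$. By planarity and uniqueness, $\pi\ge\gamma$. We discard two kinds of bad behavior.

First, $\pi$ may fail to rejoin $\gamma$ by time $t+H\tau$. Then $D_{H\tau}(t)\le\delta\tau^{1/3}$. By Proposition 3.1 this has $\bar P$-probability at most $C\delta H^{-1/3}+C\tau^{-2}$.

Second, let $F_t\in\mathcal G_t$ be the union of the following two events, where $K_1\ge3$.

- $|\gamma(t-H\tau)-X|>K_1b$.
- Some geodesic with lifetime $[t-H\tau,t]$ and both endpoints within $K_1b$ of $X$ either leaves $[X-b/\alpha_1,X+b/\alpha_1]$ or oscillates by more than $b/4$ on $[t-\alpha_1\tau,t]$.

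For given $H$, we can make $\bar P(F_t)$ as small as we wish, uniformly in large $\tau$. For the first event, take $K_1$ large and use Lemma 3.6. For the second, take $\alpha_1$ small. With a fixed position in place of $X$, that event is unlikely by Lemma 3.3, because a compact family of landscape geodesics is bounded and equicontinuous. Lemma 3.5 at scale $H\tau$ transfers this bound to the position $X$.

By Lemma 3.7(a) and (3.4),
$$\bar P(E_b(\delta)\cap F_t)\le C\delta\,\bar P(F_t)^{1/2}+C\tau^{-2}.$$

Add these bounds and their mirror images over the $J\le2B/\delta$ scales. The total is at most
$$CB\big(H^{-1/3}+\max_\tau\bar P(F_t)^{1/2}\big)+CN_0^{-2}.$$
Our choices make this less than $\zeta/2$, for every $\delta$.

Off the bad events, $\pi$ meets $\gamma$ at the times $t\pm H\tau$. Between these times both paths stay within $b/\alpha_1$ of $X$. Also $\pi-\gamma\ge b/2$ on $[t-\alpha_1\tau,t]$. So $\pi$ restricted to $[t-H\tau,t+H\tau]$ is a detour, with $\alpha$ depending only on $H$ and $\alpha_1$. ∎

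**Proposition 5.1.** *There are absolute constants $\alpha\in(0,1)$ and $C_*$ with the following property. Let $0<\delta\le1$, $N_0\ge C_*$, $n\ge N_0e^{C_*/\delta}$, $J\ge1$ and $|x|\le Jn^{2/3}$. With probability at least $1-3e^{-J}$, the geodesic from $(0,0)$ to $(x,Jn)$ has $(\alpha,\delta)$-detours with disjoint lifetimes, each of length at least $N_0$, and of total length at least $Jn/40$.*

*Proof.* Call this geodesic $\sigma$. Put $k_j=\lfloor\sigma(jn)n^{-2/3}\rfloor$ and $V=\sum_j|k_j-k_{j-1}|$. The weight $W(\sigma)$ is at least a sum of $J$ independent passage values along the chord. So by (K2), $W(\sigma)\ge-CJn^{1/3}$ with probability at least $1-e^{-J}$.

The derivation of (3.3) applies to the times $jn$, with $\tau=n$. It shows that $V\le C_1J$ with probability at least $1-2e^{-J}$. There are at most $e^{C_2J}$ sequences $(k_j)$ with $k_0=0$ and $V\le C_1J$. Both $C_1$ and $C_2$ are absolute.

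Let $K=4C_1+1$. Call $(j,k)$ *good* if every geodesic with lifetime $[jn,(j+1)n]$ and both endpoints within $Kn^{2/3}$ of $kn^{2/3}$ has disjoint $(\alpha,\delta)$-detours in the interior of its lifetime, of durations at least $N_0$ and total duration at least $n/20$. This depends only on the rows $(jn,(j+1)n]$.

For any $\zeta\le1/10$, we can choose $\alpha$ and $C_*$ so that $(j,k)$ is good with probability at least $1-2\zeta$. To see this, take $j=k=0$ and apply Lemma 3.4 with $\varepsilon=0$. With probability $1-\zeta$, each geodesic in question agrees on $[n/10,9n/10]$ with one of at most $K'$ geodesics with fixed endpoints.

Apply Lemma 5.1 to each of these, with its parameter much smaller than $\zeta/K'$, and use Markov's inequality. With probability $1-\zeta$, each of them has at least $n/4$ times in $[n/4,3n/4]$ that are midpoints of detours of duration in $[N_0,n/10]$. Vitali's covering lemma selects disjoint detours of total duration at least $n/20$.

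Now choose $\zeta$ with $e^{C_2}\cdot2\cdot(2\zeta)^{1/4}\le e^{-1}$. By a union bound, with probability at least $1-e^{-J}$ every sequence with $V\le C_1J$ contains at most $J/4$ pairs $(j,k_j)$ that are not good. Such a sequence also has at most $J/4$ steps larger than $4C_1$. The remaining $J/2$ blocks supply the detours. ∎

### 5.2. Compounding the gain

Let $\varepsilon$ be small and put $Q=\lceil\varepsilon^{-2}\rceil$. With $\alpha$ and $C_*$ from Proposition 5.1, define
$$A_k=\varepsilon(1+\alpha^2/100)^k,\qquad\delta_k=\min(1,\alpha^3A_k/4),$$
$$n_0=Q^9,\qquad n_{k+1}=Q^6\lceil Q^6n_ke^{C_*/\delta_k}\rceil.$$
Stop at the first $k_*$ with $A_{k_*}\ge Q^3$, and write $n_*=n_{k_*}$. Then $k_*\le C\log(1/\varepsilon)$. Because the $A_k$ grow geometrically,
$$\log n_*\le Ck_*\log Q+C\sum_{k<k_*}\delta_k^{-1}\le C/\varepsilon.\tag{5.1}$$

We consider only points that lie on some path from $(0,0)$ to $(0,n_*)$. A geodesic between two such points has *level $k$* if its duration is $n_k$ and its slope is at most $Q^2n_k^{-1/3}$ in absolute value. Its *window* is the set of lines within $2Q^2n_k^{2/3}$ of its initial position.

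Let $\Omega$ be the event that the following hold for the geodesics between such points.

- **(G1)** A geodesic of duration $s$ and slope in $[-1/2,1/2]$ stays within $Qs^{2/3}$ of its chord.
- **(G2)** The weights $Y$ on a geodesic of level $0$ add up to at least $n_0$.
- **(G3)** A geodesic of level $k+1$ has disjoint $(\alpha,\delta_k)$-detours of durations at least $Q^6n_k$ and total duration at least $n_{k+1}/40$.

Use (K2) with $a=Q$, and Proposition 5.1 with $J=Q^6$. By (5.1), $P(\Omega^c)\le Cn_*^4e^{-cQ}\le1/2$.

For a geodesic $\sigma$ from $p$ to $q$, let $\Phi^y(\sigma)=L^y(p,q)-L(p,q)\ge0$.

**Lemma 5.2.** *On $\Omega$, every geodesic $\sigma$ of level $k\le k_*$ satisfies*
$$\sum_{y\text{ in the window of }\sigma}\Phi^y(\sigma)\ge A_kn_k.$$

*Proof.* By (G1), the window of $\sigma$ contains all the lines that $\sigma$ visits. So the case $k=0$ follows from $\Phi^y(\sigma)\ge\varepsilon\ell^y(\sigma)$ and (G2).

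Assume the claim at level $k$, and let $\sigma$ have level $k+1$. Take the detours of (G3). Cut $\sigma$ at their endpoints, and cut each detour at its midpoint. Divide every resulting geodesic into *pieces* of duration $n_k$ and a shorter remainder. The remainders have total duration at most $5Q^{-6}n_{k+1}$.

Each piece has level $k$. Indeed, $\sigma$ and the halves of the detours have slopes at most $n_k^{-1/3}$ in absolute value. By (G1), passing from a geodesic of duration $s$ to a subpath of duration at least $s/2$ changes the slope by at most $4Qs^{-1/3}$. Repeated halving therefore bounds the slope of a piece by $CQn_k^{-1/3}$, and all intermediate slopes remain in $[-1/2,1/2]$. By (G1) and property 3 of detours, the window of each piece lies inside the window of $\sigma$.

Let $\pi$ be a detour of duration $N$. Put $R=N^{2/3}/\alpha$, and let $[x_0,x_0+R]$ be the interval in property 3. Define
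$$\phi_\pi(y)=\big(1-|y-x_0-R|/R\big)^+.$$
For a fixed $y$, follow $\sigma$, but take each detour $\pi$ with probability $\phi_\pi(y)$. Then replace each piece of the chosen route by the $y$-geodesic with the same ends. Averaging over the choices gives
$$\Phi^y(\sigma)\ge\sum_{\text{pieces }\chi}\psi_\chi(y)\Phi^y(\chi)-\sum_\pi\phi_\pi(y)\,\delta_kN^{1/3}.\tag{5.2}$$
Here $\psi_\chi=\phi_\pi$ if $\chi$ belongs to the detour $\pi$, and $\psi_\chi=1-\phi_\pi$ if $\chi$ is bypassed by $\pi$. Otherwise $\psi_\chi=1$.

Sum (5.2) over the window of $\sigma$. On the window of $\chi$, the function $\psi_\chi$ varies by at most $4Q^2n_k^{2/3}/R\le4Q^{-2}$. So the induction hypothesis gives
$$\sum_y\psi_\chi(y)\Phi^y(\chi)\ge A_k\sum_s\big(\psi_\chi(\chi(s))-4Q^{-2}\big),$$
where $s$ runs over the $n_k$ rows of $\chi$.

The function $\phi_\pi$ has slope $1/R$ on $[x_0,x_0+R]$. So by property 4,
$$\sum_s\big[\phi_\pi(\pi(s))+1-\phi_\pi(\sigma(s))\big]\ge N+\alpha^2N,$$
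where $s$ now runs over the rows of $\pi$. Since $\sum_y\phi_\pi(y)\le2R$, the cost of $\pi$ in (5.2) adds up to at most $2\delta_kN/\alpha\le\alpha^2A_kN/2$.

Each detour thus yields a net gain of at least $\alpha^2A_kN/2$. By (G3), and allowing for the remainders,
$$\sum_y\Phi^y(\sigma)\ge A_kn_{k+1}\big(1+\alpha^2/80-CQ^{-2}\big)\ge A_{k+1}n_{k+1}.\qquad∎$$

Apply Lemma 5.2 to the geodesic from $(0,0)$ to $(0,n_*)$. Its window contains at most $5Q^2n_*^{2/3}$ lines. Since $A_{k_*}\ge Q^3$ and $P(\Omega)\ge1/2$, one of these lines has $E\Phi^y\ge Qn_*^{1/3}/10$. By (K2), for small $\varepsilon$,
$$EL^y\big((0,0),(0,n_*)\big)\ge(Q/10-C)n_*^{1/3}\ge n_*^{1/3}.\tag{5.3}$$

Translate so that this line becomes the diagonal. We have $|y|\le n_*$. So a path from site $(1,1)$ to site $(n,n)$ can run through $\lfloor n/n_*\rfloor-4$ consecutive copies of the passage problem in (5.3), using at most $Cn_*$ further sites. Therefore
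$$T_n^r-4n\ge\sum_{j=1}^{\lfloor n/n_*\rfloor-4}L_j-Cn_*,\tag{5.4}$$
where the $L_j$ are independent copies of the variable in (5.3). The law of large numbers and (5.1) give
$$\kappa(r)-4\ge n_*^{-2/3}\ge e^{-C/\varepsilon}.$$
Monotonicity of $\kappa$ extends this to $r\ge1/2$. Since $1-r\le\varepsilon\le2(1-r)$ in that range, Theorem 2.1 is proved. ∎

## 6. Proofs of Theorem 2.2 and the Corollaries

### 6.1. Proof of Theorem 2.2

For $0<\lambda\le1$ we have $\lambda g_0(z/\lambda)=\sup_\rho\{\lambda\rho(1-\rho)-z\rho\}$. This lies between $g_0(z)-(1-\lambda)/4$ and $g_0(z)$. By (2.1),
$$0\le v^r(x,t)-v^1(x,t)\le t(1-\lambda(0))/4.$$
For $\rho_0\equiv1/2$ we have $v^1(0,t)=-t/4$, while the curve $w\equiv0$ gives $v^r(0,t)\ge-t\lambda(0)/4$. So the upper bound is attained.

Now $1-\lambda(0)=(\kappa(r)-4)/\kappa(r)$. The two bounds follow from Theorem 2.1 when $r\ge1/2$, and from monotonicity when $r<1/2$. By [Se, Cor. 2.1], the constant profile $\rho$ is disturbed exactly when
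$$(2\rho-1)^2<1-\lambda(0).\tag{6.1}$$
This gives the last statement, after adjusting the constants. ∎

### 6.2. Proof of Corollary 2.1

By (6.1) and Theorem 2.2, the profile is disturbed if $(2\rho-1)^2<e^{-C/(1-r)}$. It is undisturbed if $(2\rho-1)^2\ge4Ce^{-c/(1-r)}$. Take logarithms. ∎

### 6.3. Proof of Corollary 2.2

If $(1-r_n)\log n\le c$ with $c$ small, then (4.3) and (4.4) give $n^{-1/3}E|T_n^{r_n}-T_n^1|\le C/\log n$. The Tracy–Widom limit follows from that of $T_n^1$ [Jo].

For the second claim, by monotonicity we may assume $(1-r_n)\log n=C$. By (5.1) we can take $C$ so large that $n_*\le n^{1/10}$. The defect at most doubles each weight, so $\operatorname{Var}L_j=O(n_*^2)$. The right side of (5.4) then has mean at least $cn^{14/15}$ and standard deviation $O(n^{11/20})$. Chebyshev's inequality completes the proof. ∎
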